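\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Proj}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{$C^*$-algebras are $K$-spaces}
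\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Kalton predicts that, on a Banach space whose dual has finite cotype, every approximately linear functional is close to a linear one. We prove this for all $C^*$-algebras, with a universal constant. In particular, the compact and the bounded operators on a Hilbert space are $K$-spaces. A noncommutative Kalton--Roberts theorem follows: if a von Neumann algebra has no type I$_2$ summand, then a bounded function on its projections which is additive on orthogonal pairs up to $\eps$ lies within a universal multiple of $\eps$ of a linear functional.

The method applies whenever the dual space satisfies a Poincar\'e inequality on a sequence of expanders. It also proves Kalton's conjecture for Banach lattices, for the disc algebra and for $H^\infty$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{K78}, Kalton described the extensions of a Banach space $X$ by the scalar field $\K$, within the class of quasi-Banach spaces, in terms of \emph{quasi-linear functionals}. These are the homogeneous maps $F:X\to\K$ which satisfy
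\begin{equation}\label{QL}
|F(x+y)-F(x)-F(y)|\leq\eps(\|x\|+\|y\|),\quad x,y\in X,
\end{equation}
for some $\eps\geq0$. The extension defined by $F$ is called a twisted sum. It splits precisely when $F$ differs from a linear functional by a function bounded on the unit ball, and $X$ is a \emph{$K$-space} if this is so for every $F$. The space $\ell^1$ is not a $K$-space \cite{K78,Ribe}, and as a result the dual of a $K$-space must have finite cotype. Kalton conjectured that this is the only obstruction (see \cite[Section 4]{K03}).

There are two classical positive results. Spaces of nontrivial type are $K$-spaces \cite{K78}, and so are quotients of $\mathcal L_\infty$-spaces, by a theorem of Kalton and Roberts \cite{KR}. The second result covers commutative $C^*$-algebras. The dual of every $C^*$-algebra has cotype $2$ \cite{TJ}, but neither result applies to $\mathcal K(\Hs)$ or $\mathcal B(\Hs)$, and these have been standing test cases for the conjecture (see \cite{CS,CC}). Our main theorem, proved as Theorem \ref{Main}, settles them.

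\begin{maintheorem}\label{TA}
Let $A$ be a $C^*$-algebra and let $F:A\to\C$ be a homogeneous map satisfying (\ref{QL}). Then there is a linear functional $L$ on $A$ with
\[
|F(x)-L(x)|\leq1000\,\eps\|x\|,\quad x\in A.
\]
The same holds over the real field for maps $F:A_{sa}\to\R$.
\end{maintheorem}

For matrix algebras, the content of the theorem is that the constant does not depend on the size of the matrices. By the general theory of $K$-spaces \cite{K78,K03}, it follows that a quasi-Banach space is locally convex whenever it has a locally convex closed subspace with quotient isomorphic to a $C^*$-algebra. Perturbations which nearly preserve the product of an operator algebra have been studied intensively, most recently in \cite{AFT,OAI}. Those results do not apply here, since $F$ is not assumed to respect the product in any way.

Kalton and Roberts obtained their theorem by showing that a nearly additive function on an algebra of sets is uniformly close to a measure. The noncommutative counterpart of a measure is an orthogonally additive function on the projection lattice $\Proj(M)$ of a von Neumann algebra $M$. Apart from an exception in type I$_2$, bounded functions of this kind extend to linear functionals, by the work of Gleason, Christensen, Yeadon, and Bunce and Wright \cite{Gl,Chr,Ye,BW}. Theorem \ref{TA} allows us to show that this extension theorem is stable, uniformly in $M$. The proof is given as Theorem \ref{Gleason}.

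\begin{maintheorem}\label{TB}
There is a constant $K$ with the following property. Let $M$ be a von Neumann algebra with no type ${\rm I}_2$ summand, and let $\mu:\Proj(M)\to\R$ be a bounded function with
\begin{equation}\label{NA}
|\mu(p+q)-\mu(p)-\mu(q)|\leq\eps\quad\text{whenever }pq=0.
\end{equation}
Then there is a self-adjoint $\phi\in M^*$ with $|\mu(p)-\phi(p)|\leq K\eps$ for all $p\in\Proj(M)$.
\end{maintheorem}

The constant $K$ depends neither on $M$ nor on the bound for $\mu$. Taking $M=\mathbb M_n$ with $n\geq3$ gives a dimension-free approximate form of Gleason's theorem.

The method also confirms the conjecture for other classical spaces. The duals of the disc algebra and of $H^\infty$ have cotype $2$ by Bourgain's theorem \cite{Bo}, and to our knowledge it was not known whether these algebras are $K$-spaces. The three parts below are proved in Section \ref{Results} as Corollaries \ref{Criterion}, \ref{Lattices} and \ref{Hardy}.

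\begin{maintheorem}\label{TC}
\begin{enumerate}
\item If $X^*$ satisfies the Poincar\'e inequality (\ref{Poincare}), with a fixed constant, on arbitrarily large graphs of a fixed degree, then $X$ is a $K$-space.
\item A real Banach lattice is a $K$-space if and only if its dual has finite cotype.
\item The disc algebra and $H^\infty$ are $K$-spaces.
\end{enumerate}
\end{maintheorem}

We do not prove Kalton's conjecture for all Banach spaces. Part (1) reduces it to a problem about expanders, recorded as Question \ref{Q}.

Our plan has parallels with the work of Cameron, Christensen, Sinclair, Smith, White and Wiggins on the Kadison--Kastler problem \cite{CCSSWW}. They encode a perturbation of a crossed product as a bounded $2$-cocycle, and use the rigidity of an arithmetic group to find a primitive with a universal bound. Their analysis is carried out in standard position, where Hilbert space arguments are available. We work with twisted sums rather than twisted crossed products. The cocycle is now $F(x)+F(y)-F(x+y)$. We amplify $A$ to $\ell^\infty(V)\otimes A$, where $V$ is a finite quotient of an arithmetic group, and average $F$ to get an invariant functional on this algebra. An invariant quasi-linear functional is small on short sums of elements of the form $a-s\cdot a$, so it is enough to write every element of mean zero as such a sum, with control on the norms. This is done in the standard form of $A^{**}$. The theorems of \cite{CCSSWW} are not themselves used, and the rigidity we need is a spectral gap, where they need the vanishing of bounded cohomology.

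Several other ingredients have precedents. Sparse expanding graphs were brought into the subject in \cite{KR}, in the form of concentrators. The duality between bounded primitives and efficient fillings is standard in bounded cohomology \cite{MM}. Poincar\'e inequalities for noncommutative $L^1$-spaces and for lattices of finite cotype are known from the work of Ozawa \cite{Oz} and Mimura \cite{Mi}, through uniform homeomorphisms between unit spheres \cite{Ra,OS,Ch}. We include proofs of the versions required. The new steps are the passage from these inequalities to the $K$-space property in Section \ref{Flows}, the construction for $H^\infty$ in Section \ref{Function}, and the deduction of Theorem \ref{TB}.

\section{Preliminaries}\label{Prelim}

We first fix a quantitative form of the $K$-space property. Homogeneous means $F(tx)=tF(x)$ for all $t\in\K$, and linear functionals need not be continuous.

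\begin{definition}
For a homogeneous map $F:X\to\K$, let $Q(F)$ be the least $\eps$ for which (\ref{QL}) holds. Write $\kappa(X)\leq K$ if, for each $F$ with $Q(F)<\infty$, there is a linear functional $L$ with $|F(x)-L(x)|\leq KQ(F)\|x\|$ for all $x\in X$.
\end{definition}

The maps $F$ and $F-L$ have the same coboundary. Thus $\kappa(X)\leq K$ asserts that this bounded cocycle has a primitive of norm at most $KQ(F)$.

Padding a sum with zeros and adding its terms in pairs gives the standard estimate
\begin{equation}\label{Log}
\Big|F\Big(\sum_{i=1}^Ny_i\Big)-\sum_{i=1}^NF(y_i)\Big|\leq\lceil\log_2N\rceil\,Q(F)\sum_{i=1}^N\|y_i\|,
\end{equation}
as each round of additions contributes at most $Q(F)\sum_i\|y_i\|$. The next lemma, also standard, shows that the task is to remove the logarithm.

\begin{lemma}\label{HB}
Let $F:X\to\K$ be homogeneous, and suppose that $|\sum_iF(x_i)|\leq C\sum_i\|x_i\|$ for every finite family with $\sum_ix_i=0$. Then there is a linear functional $L$ with $|F(x)-L(x)|\leq C\|x\|$ for all $x\in X$.
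\end{lemma}

\begin{proof}
When $\K=\R$, define
\[
p(x)=\inf\Big\{\sum_{i=1}^k\big(F(x_i)+C\|x_i\|\big):x=\sum_{i=1}^kx_i\Big\}.
\]
Applying the hypothesis to $x_1,\dots,x_k,-x$ gives $p(x)\geq F(x)-C\|x\|$. So $p$ is a finite sublinear function, and $p(x)\leq F(x)+C\|x\|$. The Hahn--Banach theorem provides a linear $L\leq p$, and evaluating at $\pm x$ gives the estimate.

When $\K=\C$, find a real linear $L_0$ for $\re F$ and put $L(x)=L_0(x)-iL_0(ix)$. For each $x$ there is a scalar $t$ of modulus one with $|F(x)-L(x)|=\re F(tx)-L_0(tx)\leq C\|x\|$.
\end{proof}

By a \emph{graph of degree $d$} we mean a finite set $V$ together with a list $S$ of $d$ permutations $v\mapsto vs$ of $V$ which is unchanged, up to order, by inversion. Cayley graphs are the examples we need. Write $\E_v$ and $\E_s$ for the uniform averages over $V$ and $S$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ of vector valued functions refer to these averages. Put
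\[
(Pf)(v)=\E_sf(vs),\qquad Ef=\E_vf(v),
\]
where $Ef$ is regarded as a constant function. Let $\lambda=\lambda(V,S)$ be the norm of $P-E$ on $\ell^2(V)$. This is also its norm on Hilbert space valued functions $\xi$. Since $\E_{v,s}\|\xi(v)-\xi(vs)\|^2=2\langle(1-P)\xi,\xi\rangle$, we have
\begin{equation}\label{Gap}
2(1-\lambda)\|\xi-E\xi\|_2^2\leq\E_{v,s}\|\xi(v)-\xi(vs)\|^2.
\end{equation}

\begin{theorem}[Lubotzky, Phillips and Sarnak \cite{LPS}]\label{LPS}
For each prime $p\equiv1\pmod4$, there are arbitrarily large Cayley graphs of degree $p+1$ with $\lambda\leq2\sqrt p/(p+1)$.
\end{theorem}

Taking $p=401$ gives degree $402$ and $\lambda<1/10$. We use these graphs to obtain a numerical constant. The congruence quotients of $SL_3(\mathbb Z)$, with a sufficiently large generating list, would serve for everything else.

Next we turn to a von Neumann algebra $M$ acting in standard form on a Hilbert space $\Hs$. By \cite[Lemma 2.10]{Ha}, each positive $\omega\in M_*$ has the form $\langle\,\cdot\,\xi_\omega,\xi_\omega\rangle$ for a unique vector $\xi_\omega$ in the natural cone, and
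\begin{equation}\label{PS}
\|\xi_\omega-\xi_{\omega'}\|^2\leq\|\omega-\omega'\|.
\end{equation}
Each $\phi\in M_*$ has a polar decomposition \cite[Section III.4]{Ta}: there are a positive $|\phi|\in M_*$ of the same norm and a partial isometry $u\in M$ with
\begin{equation}\label{Polar}
\phi(x)=|\phi|(xu),\qquad|\phi|(x)=\phi(xu^*),\quad x\in M.
\end{equation}
The continuity of $\phi\mapsto|\phi|$ is well known. We need the following estimate.

\begin{lemma}\label{Modulus}
For $\phi,\psi\in M_*$, we have
\[
\big\||\phi|-|\psi|\big\|\leq\|\phi-\psi\|+2\|\psi\|^{1/2}\|\phi-\psi\|^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $u$ and $w$ be the partial isometries for $\phi$ and $\psi$, and put $z=u^*w-1$. As $\phi(u^*)=\|\phi\|$, we have
\[
\re|\psi|(u^*w)=\re\psi(u^*)\geq\|\phi\|-\|\phi-\psi\|\geq\|\psi\|-2\|\phi-\psi\|.
\]
Hence $|\psi|(z^*z)\leq2\|\psi\|-2\re|\psi|(u^*w)\leq4\|\phi-\psi\|$. For a contraction $x\in M$, (\ref{Polar}) gives
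\[
|\phi|(x)-|\psi|(x)=(\phi-\psi)(xu^*)+|\psi|(xz).
\]
The Cauchy--Schwarz inequality bounds the last term by $\|\psi\|^{1/2}|\psi|(z^*z)^{1/2}$.
\end{proof}

Three further published results will be quoted. None of them is needed for Theorem \ref{TA}.

\begin{theorem}[Bunce and Wright \cite{BW}]\label{BW}
Let $M$ be a von Neumann algebra with no type ${\rm I}_2$ summand. Every bounded function $\mu:\Proj(M)\to\R$ satisfying (\ref{NA}) with $\eps=0$ is the restriction of a self-adjoint element of $M^*$.
\end{theorem}

\begin{theorem}[Odell and Schlumprecht \cite{OS}, Chaatit \cite{Ch}; see {\cite[Chapter 9]{BL}}]\label{Spheres}
The unit sphere of a separable infinite dimensional Banach lattice of finite cotype is uniformly homeomorphic to the unit sphere of $\ell^2$.
\end{theorem}

\begin{theorem}[Rosenblum \cite{Ro}, Tolokonnikov \cite{To}]\label{Corona}
There is a constant $c\geq1$, independent of $d$, with the following property. If $F_1,\dots,F_d\in H^\infty$ satisfy $e^{-2}\leq\sum_j|F_j|^2\leq1$ on the open disc $\D$, then there are $G_1,\dots,G_d\in H^\infty$ with $\sum_jF_jG_j=1$ and $\sum_j|G_j|^2\leq c^2$ on $\D$.
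\end{theorem}

\section{Flows and bounded primitives}\label{Flows}

Fix a graph $(V,S)$ and a Banach space $X$. Let $\ell^\infty_0(V,X)$ be the space of functions $x:V\to X$ with $Ex=0$, in the supremum norm. We think of $a\in\ell^\infty(V\times S,X)$ as a flow carrying $a(v,s)$ from $v$ to $vs$. Its divergence is the element of $\ell^\infty_0(V,X)$ given by
\[
(\dv a)(v)=\E_s\big(a(v,s)-a(vs^{-1},s)\big).
\]
For $f:V\to X^*$, write $\langle f,x\rangle=\E_v\langle f(v),x(v)\rangle$ and $(\nabla f)(v,s)=f(v)-f(vs)$. A change of variable gives
\begin{equation}\label{Parts}
\langle f,\dv a\rangle=\E_{v,s}\langle(\nabla f)(v,s),a(v,s)\rangle.
\end{equation}
Since $S$ is symmetric, we also have
\begin{equation}\label{Laplace}
\dv a=x-Px\quad\text{when }a(v,s)=x(v).
\end{equation}

\begin{definition}
\begin{enumerate}[(i)]
\item Say that $X$ has \emph{$\gamma$-bounded flows} on $(V,S)$ if every $x\in\ell^\infty_0(V,X)$ has the form $\dv a$ with $\|a\|\leq\gamma\|x\|$.
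\item Say that a Banach space $Y$ satisfies the \emph{Poincar\'e inequality} with constant $\gamma$ on $(V,S)$ if
\begin{equation}\label{Poincare}
\|f-Ef\|_1\leq\gamma\|\nabla f\|_1\quad\text{for all }f:V\to Y.
\end{equation}
\end{enumerate}
\end{definition}

\begin{lemma}\label{Duality}
\begin{enumerate}[(i)]
\item\label{Duality1} Let $0\leq\theta<1$. Suppose that for each $x\in\ell^\infty_0(V,X)$ there is $a$ with $\|a\|\leq\gamma\|x\|$ and $\|x-\dv a\|\leq\theta\|x\|$. Then $X$ has $\gamma/(1-\theta)$-bounded flows.
\item\label{Duality2} If $X^*$ satisfies (\ref{Poincare}), then $X$ has $\gamma'$-bounded flows for every $\gamma'>\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{Duality1}). The remainder $x-\dv a$ again has mean zero. Repeat the approximation and sum the resulting geometric series of flows.

(\ref{Duality2}). Let $x\in\ell^\infty_0(V,X)$ with $\|x\|\leq1$. For each $f:V\to X^*$, (\ref{Parts}) gives
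\[
|\langle f,x\rangle|=|\langle f-Ef,x\rangle|\leq\gamma\|\nabla f\|_1=\sup_{\|a\|\leq\gamma}|\langle f,\dv a\rangle|.
\]
As $V$ is finite, these $f$ exhaust the dual of $\ell^\infty(V,X)$. By the Hahn--Banach theorem, $x$ lies in the norm closure of $\{\dv a:\|a\|\leq\gamma\}$. So (\ref{Duality1}) applies for every $\theta>0$.
\end{proof}

The next result is the link between flows and twisted sums. It replaces a single long relation in $X$ by many relations of bounded length, one at each vertex.

\begin{theorem}\label{Reduction}
Suppose that $X$ has $\gamma$-bounded flows on arbitrarily large graphs of degree $d$. Then $\kappa(X)\leq2\gamma\lceil\log_22d\rceil$.
\end{theorem}

\begin{proof}
Put $K=2\gamma\lceil\log_22d\rceil$ and let $F$ be quasi-linear. By Lemma \ref{HB} and homogeneity, it suffices to show that $|\sum_iF(x_i)|\leq KQ(F)$ whenever $x_1,\dots,x_k$ are nonzero, $\sum_ix_i=0$ and $\sum_i\|x_i\|=1$.

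Take one of the given graphs, with $m=|V|>k$. The integers $m_i=\lceil(m-k)\|x_i\|\rceil$ have sum at most $m$, so we can choose disjoint sets $V_i\subseteq V$ with $|V_i|=m_i$. Define $x(v)=mx_i/m_i$ for $v\in V_i$, and $x(v)=0$ elsewhere. Then
\begin{equation}\label{Spread}
Ex=0,\qquad\|x\|\leq\frac m{m-k},\qquad\E_vF(x(v))=\sum_iF(x_i).
\end{equation}
Write $x=\dv a$ with $\|a\|\leq\gamma\|x\|$. For each $v$, this expresses $x(v)$ as the sum of the $2d$ vectors $a(v,s)/d$ and $-a(vs^{-1},s)/d$, whose norms total at most $2\gamma\|x\|$. By (\ref{Log}) and homogeneity,
\begin{equation}\label{Vertex}
\Big|F(x(v))-\E_s\big(F(a(v,s))-F(a(vs^{-1},s))\big)\Big|\leq KQ(F)\|x\|.
\end{equation}
Each $s$ permutes $V$, so the average over $v$ of $F(a(v,s))-F(a(vs^{-1},s))$ is zero. Averaging (\ref{Vertex}) and using (\ref{Spread}), we obtain
\[
\Big|\sum_iF(x_i)\Big|\leq KQ(F)\frac m{m-k}.
\]
Now let $m\to\infty$.
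\end{proof}

\begin{remark}
When $X=\ell^\infty$, a flow can be chosen separately in each coordinate, and the max-flow min-cut theorem bounds it in terms of the edge expansion of the graph. This gives a short proof of the theorem of Kalton and Roberts that $\ell^\infty$ is a $K$-space. For matrices there are no coordinates to work with, and the standard form takes their place.
\end{remark}

\section{Passing to standard form}\label{Standard}

We now establish (\ref{Poincare}) for preduals of von Neumann algebras. A slowly varying family of functionals has slowly varying absolute values, and these are represented by vectors to which the spectral gap applies.

\begin{proposition}\label{Predual}
Let $M$ be a von Neumann algebra. Then $M_*$ satisfies the Poincar\'e inequality with constant $49$ on every graph with $\lambda\leq1/10$.
\end{proposition}

\begin{proof}
We may assume that $f:V\to M_*$ has $Ef=0$ and $\|f\|_1=1$. Put $\delta=\|\nabla f\|_1$. We must show that $\delta\geq1/49$.

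Represent $M$ in standard form on $\Hs$. Let $u_v$ be the partial isometry in the polar decomposition of $f(v)$, and put $\xi(v)=\xi_{|f(v)|}$. Thus $\|\xi\|_2=1$ and
\begin{equation}\label{Vector}
f(v)(z)=\langle zu_v\xi(v),\xi(v)\rangle,\quad z\in M.
\end{equation}
By (\ref{PS}) and Lemma \ref{Modulus},
\[
\|\xi(v)-\xi(vs)\|^2\leq\|(\nabla f)(v,s)\|+2\|f(v)\|^{1/2}\|(\nabla f)(v,s)\|^{1/2}.
\]
By the Cauchy--Schwarz inequality, the right hand side has average at most $\delta+2\delta^{1/2}$. So (\ref{Gap}) gives
\begin{equation}\label{AlmostConstant}
\|\xi-E\xi\|_2^2\leq\frac{\delta+2\delta^{1/2}}{2(1-\lambda)}.
\end{equation}

Define $x,y:V\to M$ by $x(v)=u_v^*$ and $y=Px-Ex$. Then $\langle f,x\rangle=1$ by (\ref{Polar}), while $\langle f,Ex\rangle=0$ since $Ef=0$. From (\ref{Parts}) and (\ref{Laplace}) we have $|\langle f,x-Px\rangle|\leq\delta$. Using (\ref{Vector}), it follows that
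\begin{equation}\label{Lower}
1-\delta\leq|\langle f,y\rangle|\leq\E_v\|\xi(v)\|\,\|y(v)^*\xi(v)\|\leq\big(\E_v\|y(v)^*\xi(v)\|^2\big)^{1/2}.
\end{equation}

Put $\zeta=E\xi$, a vector of norm at most $1$. The function $v\mapsto y(v)^*\zeta$ is the image of $v\mapsto u_v\zeta$ under $P-E$, so its $2$-norm is at most $\lambda$. As $\|y(v)\|\leq2$, the right hand side of (\ref{Lower}) is at most $\lambda+2\|\xi-E\xi\|_2$. Together with (\ref{AlmostConstant}), this yields
\[
1\leq\delta+\lambda+\left(\frac{2(\delta+2\delta^{1/2})}{1-\lambda}\right)^{1/2}.
\]
If $\delta\leq1/49$ and $\lambda\leq1/10$, the right hand side is at most
\[
\frac1{49}+\frac1{10}+\Big(\frac{300}{441}\Big)^{1/2}<0.95.
\]
Hence $\delta>1/49$.
\end{proof}

\section{Banach lattices and Hardy algebras}\label{Function}

For lattices, Theorem \ref{Spheres} supplies the passage to Hilbert space. The following argument is a variant of those in \cite{Oz,Mi}.

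\begin{proposition}\label{LatticePoincare}
Let $Y$ be a real Banach lattice of finite cotype. There is $\gamma$ such that $Y$ satisfies the Poincar\'e inequality with constant $\gamma$ on every graph with $\lambda\leq1/10$.
\end{proposition}

\begin{proof}
A sequence of functions violating the conclusion would take values in a separable closed sublattice. So we may assume that $Y$ is separable and, after adding a summand $\ell^2$, infinite dimensional. Let $\theta$ be a uniform homeomorphism of its unit sphere onto that of $\ell^2$. Put $\Theta(y)=\|y\|^{1/2}\theta(y/\|y\|)$ and $\Theta(0)=0$.

Then $\Theta$ is a uniform homeomorphism between the unit balls, and $\Theta(ty)=t^{1/2}\Theta(y)$ for $t\geq0$. Consequently, for each $\eta>0$ there is $C_\eta$ with
\begin{align}
\|\Theta(y)-\Theta(y')\|^2&\leq\eta(\|y\|+\|y'\|)+C_\eta\|y-y'\|,\label{Theta1}\\
\|y-y'\|&\leq\eta(\|y\|+\|y'\|)+C_\eta\|\Theta(y)-\Theta(y')\|^2,\label{Theta2}
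\end{align}
for all $y,y'\in Y$. Indeed, by homogeneity we may take $\|y\|+\|y'\|=1$. In each inequality the left hand side is then at most $2$, and it is at most $\eta$ once the distance on the right is small enough.

Let $f:V\to Y$ have $Ef=0$ and $\|f\|_1=1$, and put $\xi=\Theta\circ f$. Apply (\ref{Theta2}) with $\eta=1/4$, then (\ref{Gap}), and then (\ref{Theta1}). This gives
\begin{align*}
1\leq\E_{v,v'}\|f(v)-f(v')\|&\leq\tfrac12+2C_{1/4}\|\xi-E\xi\|_2^2\\
&\leq\tfrac12+\tfrac{10}9C_{1/4}\big(2\eta+C_\eta\|\nabla f\|_1\big)
\end{align*}
for every $\eta>0$. Choosing $\eta$ small bounds $\|\nabla f\|_1$ below by a constant depending only on $Y$.
\end{proof}

For $H^\infty$ we construct the flows directly. Given a weight on the graph, each vertex should send its contents to those neighbours where the weight is small. The next lemma makes this choice analytic. Here $c$ is the constant of Theorem \ref{Corona}, and $H^\infty$ is identified with its boundary values on $\T$.

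\begin{lemma}\label{Weights}
Let $(h_s)_{s\in S}$ be $d$ measurable functions from $\T$ to $(0,\infty)$, and put $\bar h=\E_sh_s$. There are $q_s\in H^\infty$ with
\[
\E_sq_s=1,\qquad\|q_s\|_\infty\leq c\sqrt d,\qquad\E_s|q_s|h_s^2\leq c\,\bar h^2\ \text{ almost everywhere.}
\]
\end{lemma}

\begin{proof}
Since $h_s\leq d\bar h$, the function $\log^+(h_s/\bar h)$ is bounded. So there is an outer function $\Phi_s$ with $|\Phi_s|=\min(1,\bar h^2/h_s^2)$ on $\T$. The inequality $\log^+t\leq t/e$ gives
\[
\E_s\log|\Phi_s|=-2\,\E_s\log^+(h_s/\bar h)\geq-2/e\geq-1
\]
on $\T$. As the $\Phi_s$ are outer, the same lower bound holds on $\D$. The inequality of arithmetic and geometric means now gives $e^{-2}\leq\E_s|\Phi_s|^2\leq1$ on $\D$.

Applying Theorem \ref{Corona} to the functions $\Phi_s/\sqrt d$, we obtain $g_s\in H^\infty$ with $\E_s\Phi_sg_s=1$ and $\E_s|g_s|^2\leq c^2$. Put $q_s=\Phi_sg_s$. The first two properties are immediate. The third follows from $|\Phi_s|h_s^2\leq\bar h^2$ and $\E_s|g_s|\leq c$.
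\end{proof}

\begin{proposition}\label{HardyFlows}
Let $(V,S)$ have degree $d$ and $\lambda\leq1/(32c)$, and put $C=1+c\sqrt d$. Then $H^\infty$ has $2C$-bounded flows on $(V,S)$, and the disc algebra has $4C$-bounded flows.
\end{proposition}

\begin{proof}
Fix $x\in\ell^\infty_0(V,H^\infty)$ with $\|x\|\leq1$. Regard $\ell^\infty(V,H^\infty)$ as a weak$^*$-closed subspace of $L^\infty(V\times\T)$, using the product probability measure. We first show that, for each nonzero $f\in L^1(V\times\T)$, there is an $H^\infty$-valued flow $a$ with
\begin{equation}\label{Claim}
\|a\|\leq C\quad\text{and}\quad|\langle f,x-\dv a\rangle|\leq\tfrac14\|f\|_1.
\end{equation}

Put $w=|f|+\|f\|_1$, $h=w^{1/2}$ and $y=Px=(P-E)x$. At almost every point of $\T$ we have $|y(v)|\leq1$ and $\E_v|y(v)|\leq\|y\|_2\leq\lambda$. For each $v$, apply Lemma \ref{Weights} to the functions $h_s=h(vs)$, whose mean is $(Ph)(v)$, and call the resulting functions $q_{v,s}$. Define
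\[
a(v,s)=x(v)+q_{v,s}\,y(v),
\]
so that $\|a\|\leq C$. By (\ref{Laplace}) and the identity $\E_sq_{v,s}=1$,
\[
(x-\dv a)(v)=\E_s\,q_{vs^{-1},s}\,y(vs^{-1}).
\]
Changing variables and using the last estimate of Lemma \ref{Weights}, we obtain
\begin{equation}\label{Remainder}
|\langle f,x-\dv a\rangle|\leq\int_\T\E_{v,s}\,w(vs)|q_{v,s}||y(v)|\leq c\int_\T\E_v\,(Ph)(v)^2|y(v)|.
\end{equation}
Now $(Ph)^2\leq2|(P-E)h|^2+2(Eh)^2$, and $(Eh)^2\leq Ew$. At almost every point of $\T$, the last integrand is therefore at most $2\lambda^2Ew+2\lambda Ew\leq4\lambda Ew$. Since $\|w\|_1=2\|f\|_1$, the right hand side of (\ref{Remainder}) is at most $8c\lambda\|f\|_1$. This proves (\ref{Claim}).

Let $\mathcal C$ be the set of sums $\dv a+x'$, where $a$ and $x'$ are $H^\infty$-valued, $\|a\|\leq C$ and $\|x'\|\leq1/2$. It is convex, balanced and weak$^*$-compact. If $x\notin\mathcal C$, then there is $f\in L^1(V\times\T)$ with
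\[
\re\langle f,x\rangle>\sup_{\|a\|\leq C}\re\langle f,\dv a\rangle+\tfrac12\|f\|_*,
\]
where $\|f\|_*$ is the norm of $f$ as a functional on $\ell^\infty(V,H^\infty)$. This norm is nonzero, and it equals the distance from $f$ to the preannihilator of $\ell^\infty(V,H^\infty)$. We may therefore assume that $\|f\|_1\leq2\|f\|_*$, and then (\ref{Claim}) gives a contradiction. So $x\in\mathcal C$, and Lemma \ref{Duality} (\ref{Duality1}) with $\theta=1/2$ completes the proof for $H^\infty$.

Finally, suppose that $x$ takes values in the disc algebra, and write $x=\dv a$ with $a$ taking values in $H^\infty$ and $\|a\|\leq2C\|x\|$. Composing with the dilation $z\mapsto rz$, for $r<1$, gives $x_r=\dv a_r$, where $a_r$ takes values in the disc algebra and $\|a_r\|\leq\|a\|$. For $r$ near $1$ we have $\|x-x_r\|\leq\|x\|/2$, so Lemma \ref{Duality} (\ref{Duality1}) applies again.
\end{proof}

\section{$K$-spaces and nearly additive measures}\label{Results}

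It remains to assemble the results of the introduction. We start with Theorem \ref{TA}, in a form which includes Banach space quotients.

\begin{theorem}\label{Main}
Let $A$ be a $C^*$-algebra. If $X$ is the quotient of $A$ by a closed linear subspace, then $\kappa(X)\leq1000$. The real Banach space $A_{sa}$ also has $\kappa(A_{sa})\leq1000$.
\end{theorem}

\begin{proof}
Use the graphs of Theorem \ref{LPS} with $p=401$, which have $d=402$ and $\lambda<1/10$. The space $X^*$ is isometric to a subspace of $A^*=(A^{**})_*$. By Proposition \ref{Predual} and Lemma \ref{Duality} (\ref{Duality2}), $X$ has $50$-bounded flows on these graphs. In particular this holds for $A$. If $x=\dv a$ takes self-adjoint values, then $x=\dv\big((a+a^*)/2\big)$, so it holds for $A_{sa}$ too. Theorem \ref{Reduction} gives the constant $2\cdot50\cdot\lceil\log_2804\rceil=1000$.
\end{proof}

We next deduce Theorem \ref{TB}. An ultrafilter argument based on Theorem \ref{BW} shows that a nearly additive measure has a nearly linear extension. Theorem \ref{Main} then corrects this extension within the original algebra.

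\begin{theorem}\label{Gleason}
For a bounded function $\mu:\Proj(M)\to\R$, let
\[
\Delta(\mu)=\inf_{\phi=\phi^*\in M^*}\ \sup_{p\in\Proj(M)}|\mu(p)-\phi(p)|.
\]
There is a universal constant $K_0$ such that $\Delta(\mu)\leq K_0\eps$ whenever $M$ has no type ${\rm I}_2$ summand and $\mu$ satisfies (\ref{NA}).
\end{theorem}

\begin{proof}
Suppose not. Then for each $k\in\mathbb N$ there are $M_k$, $\mu_k$ and $\eps_k$ as in the statement with $\Delta(\mu_k)>k\eps_k$. After rescaling and subtracting a bounded functional, we may assume that
\[
\Delta(\mu_k)=1,\qquad|\mu_k|\leq2,\qquad\eps_k<1/k.
\]
Taking $p=q=0$ in (\ref{NA}) shows that $|\mu_k(0)|\leq\eps_k$.

Fix Borel functions $\beta_j:[0,1]\to\{0,1\}$ with $t=\sum_{j\geq1}2^{-j}\beta_j(t)$. Necessarily $\beta_j(0)=0$ and $\beta_j(1)=1$. For a nonzero self-adjoint $x\in M_k$, define projections $p_j^\pm(x)=\beta_j(x_\pm/\|x\|)$, and put $p_j^\pm(0)=0$. Then
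\begin{equation}\label{Binary}
x=\|x\|\sum_{j\geq1}2^{-j}\big(p_j^+(x)-p_j^-(x)\big),
\end{equation}
with convergence in norm. Define
\begin{equation}\label{Extension}
F_k(x)=\|x\|\sum_{j\geq1}2^{-j}\big(\mu_k(p_j^+(x))-\mu_k(p_j^-(x))\big).
\end{equation}
This map is real homogeneous on $(M_k)_{sa}$. It satisfies $|F_k(x)|\leq4\|x\|$, so $Q(F_k)\leq8$, and $F_k(p)=\mu_k(p)-\mu_k(0)$ for every projection $p$.

Let $\omega$ be a free ultrafilter on $\mathbb N$, and let $M=\prod_kM_k$ be the von Neumann algebra of bounded sequences. It has no type I$_2$ summand. The function $(p_k)_k\mapsto\lim_\omega\mu_k(p_k)$ on $\Proj(M)$ is bounded and exactly additive on orthogonal pairs. By Theorem \ref{BW}, it extends to some $\Phi\in M^*$.

If $I\notin\omega$, then $\Phi$ vanishes on every projection supported on $I$, and hence on every element supported on $I$. By continuity, $\Phi$ vanishes on all $(x_k)_k$ with $\lim_\omega\|x_k\|=0$.

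Now let $x=(x_k)_k\in M_{sa}$, and put
\[
t=\lim_\omega\|x_k\|,\qquad x'=\sum_{j\geq1}2^{-j}\big(p_j^+(x_k)-p_j^-(x_k)\big)_k\in M.
\]
The series in (\ref{Extension}) converges uniformly in $k$, so $\lim_\omega F_k(x_k)=t\,\Phi(x')$. By (\ref{Binary}), the entries of $x-tx'$ tend to zero in norm along $\omega$. Therefore
\begin{equation}\label{Limit}
\lim_\omega F_k(x_k)=\Phi(x),\quad x\in M_{sa}.
\end{equation}

Choose self-adjoint $x_k,y_k\in M_k$ with $\|x_k\|+\|y_k\|=1$ and
\[
|F_k(x_k+y_k)-F_k(x_k)-F_k(y_k)|\geq Q(F_k)/2.
\]
Since $\Phi$ is additive, (\ref{Limit}) gives $\lim_\omega Q(F_k)=0$. By Theorem \ref{Main}, there are real linear functionals $L_k$ on $(M_k)_{sa}$ with $|F_k(x)-L_k(x)|\leq1000\,Q(F_k)\|x\|$. Each $L_k$ is bounded, because $F_k$ is bounded on the unit ball, so it extends to a self-adjoint element of $M_k^*$. Evaluating on projections gives
\[
1=\Delta(\mu_k)\leq1000\,Q(F_k)+\eps_k.
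\]
The right hand side tends to zero along $\omega$, which is a contradiction.
\end{proof}

Theorem \ref{TB} follows with $K=K_0+1$ when $\eps>0$, and it is Theorem \ref{BW} when $\eps=0$.

\begin{remark}
The proof gives no numerical value for $K$. Both hypotheses of Theorem \ref{TB} are needed even when $\eps=0$. Gleason's theorem fails for $\mathbb M_2$, and composing a vector state on $\mathbb M_3$ with a discontinuous additive map $\R\to\R$ gives an unbounded additive function on the projections.
\end{remark}

The remaining corollaries make up Theorem \ref{TC}.

\begin{corollary}\label{Criterion}
Suppose that $X^*$ satisfies the Poincar\'e inequality with constant $\gamma$ on arbitrarily large graphs of degree $d$. Then $\kappa(X)\leq2\gamma'\lceil\log_22d\rceil$ for every $\gamma'>\gamma$. In particular, $X$ is a $K$-space.
\end{corollary}

\begin{proof}
Combine Lemma \ref{Duality} (\ref{Duality2}) with Theorem \ref{Reduction}.
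\end{proof}

\begin{corollary}\label{Lattices}
A real Banach lattice $X$ is a $K$-space if and only if $X^*$ has finite cotype.
\end{corollary}

\begin{proof}
Finite cotype of the dual is necessary for every Banach space \cite[Section 4]{K03}. For sufficiency, apply Proposition \ref{LatticePoincare} to $X^*$, and then Corollary \ref{Criterion} with the graphs of degree $402$ from Theorem \ref{LPS}.
\end{proof}

\begin{corollary}\label{Hardy}
The disc algebra and $H^\infty$ are $K$-spaces.
\end{corollary}

\begin{proof}
Choose a prime $p\equiv1\pmod4$ with $2\sqrt p/(p+1)\leq1/(32c)$. Proposition \ref{HardyFlows} applies to the graphs of degree $p+1$ in Theorem \ref{LPS}, and Theorem \ref{Reduction} completes the proof.
\end{proof}

Bourgain's theorem was not used here, so Corollary \ref{Hardy} gives another proof that the dual of the disc algebra has finite cotype, though without the exponent $2$.

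By Corollary \ref{Criterion}, Kalton's conjecture would follow in full from a positive answer to the next question. It is a form of a well known problem in the theory of nonlinear spectral gaps (see \cite{MN}). The graphs are allowed to depend on the space.

\begin{question}\label{Q}
Does every Banach space of finite cotype satisfy (\ref{Poincare}), with a fixed constant, on arbitrarily large graphs of some fixed degree?
\end{question}

\begin{thebibliography}{99}

\bibitem{AFT} V.~Alekseev, I.~Farah and A.~Thom, \emph{Ulam stability for classes of nuclear $C^*$-algebras}, preprint, arXiv:2606.03757, 2026.

\bibitem{BL} Y.~Benyamini and J.~Lindenstrauss, \emph{Geometric nonlinear functional analysis, Vol.~1}, Amer. Math. Soc. Colloq. Publ. 48, 2000.

\bibitem{Bo} J.~Bourgain, \emph{New Banach space properties of the disc algebra and $H^\infty$}, Acta Math. \textbf{152} (1984), 1--48.

\bibitem{BW} L.~J.~Bunce and J.~D.~M.~Wright, \emph{Complex measures on projections in von Neumann algebras}, J. London Math. Soc. (2) \textbf{46} (1992), 269--279.

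\bibitem{CS} F.~Cabello S\'anchez, \emph{Nonlinear centralizers in homology II. The Schatten classes}, Rev. Mat. Iberoam. \textbf{37} (2021), 2309--2346.

\bibitem{CC} F.~Cabello S\'anchez and J.~M.~F.~Castillo, \emph{Homological methods in Banach space theory}, Cambridge University Press, 2023.

\bibitem{CCSSWW} J.~Cameron, E.~Christensen, A.~M.~Sinclair, R.~R.~Smith, S.~White and A.~D.~Wiggins, \emph{Kadison--Kastler stable factors}, Duke Math. J. \textbf{163} (2014), 2639--2686.

\bibitem{Ch} F.~Chaatit, \emph{On uniform homeomorphisms of the unit spheres of certain Banach lattices}, Pacific J. Math. \textbf{168} (1995), 11--31.

\bibitem{Chr} E.~Christensen, \emph{Measures on projections and physical states}, Comm. Math. Phys. \textbf{86} (1982), 529--538.

\bibitem{Gl} A.~M.~Gleason, \emph{Measures on the closed subspaces of a Hilbert space}, J. Math. Mech. \textbf{6} (1957), 885--893.

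\bibitem{Ha} U.~Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. \textbf{37} (1975), 271--283.

\bibitem{K78} N.~J.~Kalton, \emph{The three space problem for locally bounded $F$-spaces}, Compositio Math. \textbf{37} (1978), 243--276.

\bibitem{K03} N.~J.~Kalton, \emph{Quasi-Banach spaces}, Handbook of the geometry of Banach spaces, Vol.~2, North-Holland, 2003, 1099--1130.

\bibitem{KR} N.~J.~Kalton and J.~W.~Roberts, \emph{Uniformly exhaustive submeasures and nearly additive set functions}, Trans. Amer. Math. Soc. \textbf{278} (1983), 803--816.

\bibitem{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak, \emph{Ramanujan graphs}, Combinatorica \textbf{8} (1988), 261--277.

\bibitem{MM} S.~Matsumoto and S.~Morita, \emph{Bounded cohomology of certain groups of homeomorphisms}, Proc. Amer. Math. Soc. \textbf{94} (1985), 539--544.

\bibitem{MN} M.~Mendel and A.~Naor, \emph{Nonlinear spectral calculus and super-expanders}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{119} (2014), 1--95.

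\bibitem{Mi} M.~Mimura, \emph{Sphere equivalence, Banach expanders, and extrapolation}, Int. Math. Res. Not. (2015), 4372--4391.

\bibitem{OS} E.~Odell and T.~Schlumprecht, \emph{The distortion problem}, Acta Math. \textbf{173} (1994), 259--281.

\bibitem{OAI} OpenAI, \emph{Universal strong Kadison--Kastler stability}, preprint, github.com/openai/math, 2026.

\bibitem{Oz} N.~Ozawa, \emph{A note on non-amenability of $\mathcal B(\ell_p)$ for $p=1,2$}, Internat. J. Math. \textbf{15} (2004), 557--565.

\bibitem{Ra} Y.~Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces}, J. Operator Theory \textbf{48} (2002), 41--68.

\bibitem{Ribe} M.~Ribe, \emph{Examples for the nonlocally convex three space problem}, Proc. Amer. Math. Soc. \textbf{73} (1979), 351--355.

\bibitem{Ro} M.~Rosenblum, \emph{A corona theorem for countably many functions}, Integral Equations Operator Theory \textbf{3} (1980), 125--137.

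\bibitem{Ta} M.~Takesaki, \emph{Theory of operator algebras I}, Springer, 1979.

\bibitem{To} V.~A.~Tolokonnikov, \emph{Estimates in Carleson's corona theorem and finitely generated ideals in the algebra $H^\infty$}, Funktsional. Anal. i Prilozhen. \textbf{14} (1980), no.~4, 85--86.

\bibitem{TJ} N.~Tomczak-Jaegermann, \emph{The moduli of smoothness and convexity and the Rademacher averages of trace classes $S_p$ $(1\leq p<\infty)$}, Studia Math. \textbf{50} (1974), 163--182.

\bibitem{Ye} F.~J.~Yeadon, \emph{Finitely additive measures on projections in finite $W^*$-algebras}, Bull. London Math. Soc. \textbf{16} (1984), 145--150.

\end{thebibliography}

\end{document}
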